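\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\bx}{\mathbf x}
\newcommand{\one}{\mathbf 1}
\newcommand{\br}[1]{\langle #1\rangle}
\allowdisplaybreaks

\begin{document}

\title[Multi-parameter flag multipliers]{The H\"ormander multiplier theorem:
The multi-parameter flag case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it Mathematics Subject Classification:} Primary 42B15. Secondary 42B25, 42B30}
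\thanks{{\it Keywords and phrases:} Multilinear multipliers, flag paraproducts,
H\"ormander multipliers, product Hardy spaces}

\begin{abstract}
We study multilinear multipliers whose symbols are products of multi-parameter
H\"ormander symbols, each depending on a subset of the frequencies. If any two of these
subsets are nested or disjoint, we prove boundedness on products of Lebesgue and Hardy
spaces, in any number of parameters and with the sharp smoothness threshold for every
factor. This includes the trilinear bi-parameter flag paraproduct with nested
singularities. If two of the subsets cross and there are at least two parameters, we
show that boundedness fails for all indices, even for smooth symbols.
\end{abstract}

\maketitle

\section{Introduction}

A bounded function $\si$ on $(\R^n)^m$ acts on Schwartz functions by
$$
T_\si(f_1,\dots,f_m)(x)=\int_{(\R^n)^m}\si(\xi_1,\dots,\xi_m)
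\prod_{i=1}^m\wh f_i(\xi_i)\,e(x\cdot\xi_i)\,d\xi ,
\qquad e(t)=e^{2\pi\sqrt{-1}\,t}.
$$
One wants to know how singular and how rough $\si$ can be if $T_\si$ is to map
$L^{p_1}\times\dots\times L^{p_m}$ to $L^p$, where $1/p=1/p_1+\dots+1/p_m$.

Mihlin's condition, which allows a singularity at the origin, is sufficient
\cite{CM,KS,GT}. Marcinkiewicz's condition is not \cite{GK}. Two intermediate classes
have been studied at length. In the first, $\R^n$ is a product of $d$ factors and $\si$
satisfies Mihlin's condition in each factor separately. These \emph{$d$-parameter}
symbols were treated by Muscalu, Pipher, Tao and Thiele \cite{MPTT1,MPTT2}. The second
class consists of the \emph{flag} symbols
\begin{equation}\label{flag}
\si(\xi_1,\dots,\xi_m)=\prod_{S\in\cS}\si_S(\xi_S),\qquad \xi_S=(\xi_i)_{i\in S},
\end{equation}
where $\cS$ is a family of nonempty subsets of $\{1,\dots,m\}$ and the $\si_S$ are Mihlin
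symbols. They were introduced by Muscalu \cite{Mu}, who proved the boundedness of
$a(\xi_1,\xi_2)b(\xi_2,\xi_3)$. See \cite{MT} for estimates on Hardy spaces and
\cite{GMS} for an application to water waves.

The multi-parameter flag problem asks whether the two classes can be combined, that is,
whether \eqref{flag} is a multiplier when the factors are $d$-parameter symbols. To our
knowledge this has been open already for
\begin{equation}\label{model}
a(\xi_1,\xi_2)\,b(\xi_1,\xi_2,\xi_3),\qquad d=2 .
\end{equation}
Lu, Pipher and Zhang \cite{LPZ} reduced this case to one with a special symbol. Muscalu
and Zhai \cite{MZ} obtained estimates when two of the three inputs are tensor products.
Benea and Zhai \cite{BZ} proved the corresponding Leibniz rules by a method that avoids
the multiplier problem.

The question of roughness goes back, in the multilinear setting, to Tomita \cite{To}.
For a single symbol and one parameter, Grafakos, He and Honz\'ik \cite{GHH} found the
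threshold of $n/2$ derivatives in the bilinear local $L^2$ case. Their result was
extended in \cite{GN,GHHP}. For a single multi-parameter symbol there are theorems with
$L^2$-based Sobolev conditions \cite{CL,CHLPZ}, which need more than $m/2$ derivatives
per dimension.

In this paper we determine the families $\cS$ for which the multi-parameter flag problem
has a positive answer, and the number of derivatives that each factor needs.

Let $\R^n=\R^{n_1}\times\dots\times\R^{n_d}$. We write $x=(x^1,\dots,x^d)$,
$2^kx=(2^{k_1}x^1,\dots,2^{k_d}x^d)$ for $k\in\Z^d$, and
$\xi_S^\nu=(\xi_i^\nu)_{i\in S}$. On any Euclidean space, $\theta$ denotes a fixed smooth
radial function equal to $1$ for $|\eta|\le1$ and to $0$ for $|\eta|\ge2$. Put
$\psi=\theta-\theta(2\,\cdot)$ and $\Psi(\xi_S)=\prod_\nu\psi(\xi_S^\nu)$. For
$s\in(0,\infty)^d$ the H\"ormander norm of $\si_S$ is
$$
\|\si_S\|_{s}=\sup_{k\in\Z^d}\|\si_S(2^k\cdot)\Psi\|_{\Lambda^s},\qquad
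\|g\|_{\Lambda^s}=\sup_{\mu\in\N_0^d}2^{\mu\cdot s}\|\Delta_\mu g\|_{L^\infty}.
$$
Here $\Delta_\mu$ is the product over $\nu$ of the inhomogeneous Littlewood--Paley
operators of index $\mu_\nu$ acting in the variable $\xi_S^\nu$. Thus $\Lambda^s$ is the
H\"older--Zygmund space of mixed smoothness $s$. The product Hardy space has the
quasi-norm
$$
\|f\|_{H^p}=\Big\|\Big(\sum_{k\in\Z^d}|\Psi(2^{-k}D)f|^2\Big)^{1/2}\Big\|_{L^p},
\qquad 0<p<\infty,
$$
which is equivalent to $\|f\|_{L^p}$ if $p>1$. We set $H^\infty=L^\infty$. Throughout,
$0<p_i\le\infty$ and $1/p=\sum_i1/p_i>0$, and
$$
\frac1{p_S}=\sum_{i\in S}\frac1{p_i},\qquad
\kappa_S=\sum_{i\in S}\max\Big\{\frac12,\frac1{p_i}\Big\}
-\min\Big\{\frac12,\frac1{p_S}\Big\}.
$$
A family $\cS$ is \emph{laminar} if any two of its members are nested or disjoint. Our
main result reads as follows.

\begin{thm}\label{main}
Let $m,d\ge1$ and let $\cS$ be laminar. For every $S\in\cS$ suppose that $p_S<\infty$
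and that $s_S=(s_{S,1},\dots,s_{S,d})$ satisfies $s_{S,\nu}>n_\nu\kappa_S$ for all $\nu$.
Then
\begin{equation}\label{est}
\|T_\si(f_1,\dots,f_m)\|_{L^p}\le C\prod_{S\in\cS}\|\si_S\|_{s_S}
\prod_{i=1}^m\|f_i\|_{H^{p_i}}
\end{equation}
for all symbols \eqref{flag} and all Schwartz functions $f_1,\dots,f_m$.
\end{thm}

In particular, \eqref{model} is a multiplier for all $1<p_1,p_2,p_3\le\infty$ with $p_1$
and $p_2$ not both infinite. For a single bilinear symbol in the local $L^2$ case we have
$\kappa_S=1/2$, so the threshold of \cite{GHH} holds in each parameter.

With two or more parameters, laminarity cannot be dropped.

\begin{thm}\label{cross}
Let $d\ge2$ and suppose that $\cS$ is not laminar. Then \eqref{est} fails for every
choice of the indices $p_i$ and $s_S$.
\end{thm}

Thus Muscalu's theorem on $a(\xi_1,\xi_2)b(\xi_2,\xi_3)$ has no bi-parameter analogue.
The other hypotheses of Theorem~\ref{main} are also necessary, apart from the case of
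equality.

\begin{thm}\label{nec}
If \eqref{est} holds for all symbols \eqref{flag}, then $p_S<\infty$ and
$s_{S,\nu}\ge n_\nu\kappa_S$ for all $S\in\cS$ and all $\nu$.
\end{thm}

In one parameter every family can be reduced to laminar ones.

\begin{cor}\label{one}
Let $d=1$ and let $\cS$ be any family with $p_S<\infty$ for all $S\in\cS$. Then
\eqref{est} holds if $s_S>n\kappa_{\{1,\dots,m\}}$ for all $S\in\cS$.
\end{cor}

For smooth symbols these results give a complete answer: all flag multipliers of type
$\cS$ are bounded if and only if every $p_S$ is finite and either $d=1$ or $\cS$ is
laminar. By the Sobolev embedding, Theorem~\ref{main} also holds with the product Sobolev
space $L^r_s$ in place of $\Lambda^s$ when $r$ is large. We do not determine the least
such $r$, and we do not claim that the smoothness in Corollary~\ref{one} is minimal.

The proof of Theorem~\ref{main} is an induction over the members of $\cS$. The induction
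hypothesis controls all frequency truncations of the operator. In each parameter the
scales are summed in $\ell^\infty$, $\ell^2$ or $\ell^1$, according as no frequency, one
frequency or two frequencies are required to be as large as the truncation. The main
lemma shows that the $\ell^\infty$ estimates follow from the others. This imitates the
splitting of a process, in each time variable, into a martingale and a part of bounded
variation; compare \cite{CW}. We also use the level set decomposition of Chang and
Fefferman \cite{CF}. To count derivatives we use local $L^2$ norms, in the spirit of
Kato, Miyachi and Tomita \cite{KMT}, in whose work $-n\kappa_S$ is the critical order for
one-parameter symbols of type $S_{0,0}$.

\section{Preliminaries}

For $k\in\Z^d$ let $\br k=\sum_\nu n_\nu k_\nu$. Inequalities between vectors are meant
componentwise, and $k_A=(k_\nu)_{\nu\in A}$. For a kernel $\ga$ on $\R^n$ we write
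$\ga_k(x)=2^{\br k}\ga(2^kx)$. A rectangle is a product of $d$ cubes, and $\cR_k$ is the
set of dyadic rectangles with side lengths $2^{-k_1},\dots,2^{-k_d}$. The maximal operator
$M$ and the weight classes $A_q$ and $A_\infty=\bigcup_qA_q$ are defined with rectangles.
We put $M_tg=M(|g|^t)^{1/t}$.

For $\tau\in\{0,1,2\}^d$ we norm sequences indexed by $\Z^d$ by
$$
\|a\|_{X_\tau}=\sum_{(k_\nu:\ \tau_\nu=2)}\Big(\sum_{(k_\nu:\ \tau_\nu=1)}\
\sup_{(k_\nu:\ \tau_\nu=0)}|a_k|^2\Big)^{1/2}.
$$
The index $k_\nu$ carries the exponent $2/\tau_\nu$. By Minkowski's inequality, taking
these norms in any other order gives a quantity that is no larger. Hence
$\|a\|_{X_\tau}$ increases with $\tau$, and by H\"older's inequality
\begin{equation}\label{hol}
\|ab\|_{X_\tau}\le\|a\|_{X_{\tau'}}\|b\|_{X_{\tau''}}\qquad\text{if }\tau=\tau'+\tau''.
\end{equation}

We use the weighted Littlewood--Paley inequalities and three other standard facts. The
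first is the Fefferman--Stein inequality
\begin{equation}\label{FS}
\|(M_tg_k)_k\|_{L^q(w;X_\tau)}\lesssim\|(g_k)_k\|_{L^q(w;X_\tau)},
\end{equation}
valid if $0<t<q<\infty$, $t<2/\tau_\nu$ for all $\nu$, and $w\in A_{q/t}$. The second is
$A_\infty$ extrapolation: if a family of pairs of functions satisfies
$\|f\|_{L^q(w)}\lesssim\|g\|_{L^q(w)}$ for one $q\in(0,\infty)$ and all $w\in A_\infty$,
then it does so for all $q\in(0,\infty)$ and all $w\in A_\infty$. For both we refer to
\cite[Chapter 3]{CMP}; rectangles form a Muckenhoupt basis.

The third concerns bounded functions $u$, with values in a Hilbert space, that are
\emph{band-limited at scale $k$}. This means that $|\xi^\nu|\le c2^{k_\nu}$ on the
spectrum of $u$, for all $\nu$ and a fixed $c$. For all $t,N>0$ the
Plancherel--P\'olya--Peetre inequality \cite[Chapter 1]{Tr} gives
\begin{equation}\label{PP}
|u(x)|^t\lesssim\int|u(x+2^{-k}z)|^t(1+|z|)^{-N}\,dz .
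\end{equation}
It follows that, for every Schwartz function $\phi$,
\begin{equation}\label{PP2}
|\phi_k*u(x')|\lesssim M_tu(x)\qquad\text{if }x,x'\in R\in\cR_k .
\end{equation}

Let $B\subset\{1,\dots,d\}$. A \emph{$B$-kernel} is a product
$\ga=\ga^1\otimes\dots\otimes\ga^d$ of smooth functions supported in the unit balls, with
$\int\ga^\nu=0$ for $\nu\in B$. If $K$ is compact and $\xi^\nu\ne0$ on $K$ for
$\nu\in B$, there is a $B$-kernel with $\wh\ga\ne0$ on $K$: take for $\ga^\nu$ a narrow
bump function or its Laplacian.

\begin{lm}\label{level}
Let $a_k\ge0$ be constant on each rectangle of $\cR_k$, with $\|(a_k)\|_{X_\tau}<\infty$
a.e. For $h\in\Z$ let $\Omega_h=\{\|(a_k)\|_{X_\tau}>2^h\}$, and let $E_k^h$ be the union
of those $R\in\cR_k$ for which $|R\cap\Omega_h|>|R|/2\ge|R\cap\Omega_{h+1}|$. Then
$a_k=\sum_ha_k\one_{E_k^h}$ and
$$
\|(a_k\one_{E_k^h})_k\|_{L^q(w;X_\tau)}\lesssim2^hw(\Omega_h)^{1/q},
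\qquad 0<q<\infty,\quad w\in A_\infty .
$$
\end{lm}

\begin{proof}
A rectangle on which $a_k>0$ satisfies the condition for exactly one $h$. We have
$a_k\one_{E_k^h}\le2^{1/t}M_t(a_k\one_{E_k^h\setminus\Omega_{h+1}})$. The $X_\tau$ norm of
$(a_k\one_{E_k^h\setminus\Omega_{h+1}})_k$ is at most $2^{h+1}$. It vanishes outside the
set $\{M\one_{\Omega_h}>1/2\}$, whose $w$-measure is $O(w(\Omega_h))$. Now apply
\eqref{FS} with small $t$.
\end{proof}

Next we need a vector-valued form of the domination of the maximal function by the square
function in product Hardy spaces; see \cite{GS,CF} for the scalar theory.

\begin{lm}\label{max}
Let $0<q<\infty$ and $B\subset\{1,\dots,d\}$. For $j\in\Z^B$ and $a,b$ in countable sets,
let $u_{a,b,j}$ be continuous functions on $\R^n$ with values in a separable Hilbert
space. Suppose that $\sum_j\|u_{a,b,j}\|_{L^\infty}<\infty$ and that
$c^{-1}2^{j_\nu}\le|\xi^\nu|\le c2^{j_\nu}$ on the spectrum of $u_{a,b,j}$ for
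$\nu\in B$. Then
$$
\Big\|\sum_a\Big(\sum_b\sup_{k\in\Z^B}\Big|\sum_{j\le k}u_{a,b,j}\Big|^2\Big)^{1/2}
\Big\|_{L^q}\lesssim
\Big\|\sum_a\Big(\sum_{b,j}|u_{a,b,j}|^2\Big)^{1/2}\Big\|_{L^q}.
$$
\end{lm}

\begin{proof}
Freezing the other variables, we may assume that $B=\{1,\dots,d\}$. By Fatou's lemma we
may assume that only finitely many of the functions are nonzero. It is enough to prove,
for a single sequence $(u_j)$, that
\begin{equation}\label{w1}
\int\sup_k\Big|\sum_{j\le k}u_j\Big|\,w\lesssim\int\Big(\sum_j|u_j|^2\Big)^{1/2}w,
\qquad w\in A_\infty .
\end{equation}
Indeed, we can then extrapolate to $L^2(w)$ and sum in $b$, extrapolate to $L^1(w)$ and
sum in $a$, and extrapolate to $L^q$.

Fix $1<r<\infty$ with $w\in A_r$, and a $B$-kernel $\ga$ with $\wh\ga\ne0$ on
$\prod_\nu\{c^{-1}\le|\xi^\nu|\le c\}$. We claim that for arbitrary functions $g_j$,
\begin{equation}\label{w2}
\Big\|\sup_k\Big|\sum_{j\le k}\ga_j*g_j\Big|\Big\|_{L^r(w)}
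\lesssim\Big\|\Big(\sum_j|g_j|^2\Big)^{1/2}\Big\|_{L^r(w)} .
\end{equation}
Let $\varphi^\nu\in C_c^\infty(\R^{n_\nu})$ have integral one. For integers $j,k$,
smoothness and cancellation show that $\one_{j\le k}\ga^\nu_j-\varphi^\nu_k*\ga^\nu_j$ is
bounded by $C2^{-|j-k|}$ times the $L^1$-normalized characteristic function of the ball
$\{|x^\nu|\le C2^{-\min(j,k)}\}$. We use this in each parameter and multiply out. The
supremum in \eqref{w2} is then bounded by a multiple of
$$
\sum_{B'\subset B}\ \sup_{j_{B\setminus B'}}
M\Big(\sum_{j_{B'}}\Big(\bigotimes_{\nu\in B'}\ga^\nu_{j_\nu}\Big)*g_j\Big),
$$
where the convolution acts in the variables $x^\nu$, $\nu\in B'$. We replace the supremum
by an $\ell^2$ sum, and apply \eqref{FS} and the Littlewood--Paley inequality in these
variables. This proves \eqref{w2}.

Write $u_j=\ga_j*v_j$ with $v_j=\phi_j*u_j$, where $\phi$ is a Schwartz function. On each
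$R\in\cR_j$ let $a_j=\sup_R|v_j|$. By \eqref{PP2} and \eqref{FS},
$\|(a_j)\|_{L^1(w;\ell^2)}\lesssim\|(u_j)\|_{L^1(w;\ell^2)}$. Apply Lemma~\ref{level} to
$(a_j)$ with $X_\tau=\ell^2$, and set
$$
G_h=\sup_k\Big|\sum_{j\le k}\ga_j*(v_j\one_{E_j^h})\Big| .
$$
This function vanishes outside a set $\{M\one_{\Omega_h}>c'\}$, of $w$-measure
$O(w(\Omega_h))$. H\"older's inequality, \eqref{w2} and Lemma~\ref{level} give
$\int G_hw\lesssim2^hw(\Omega_h)$. Summing in $h$ we obtain \eqref{w1}.
\end{proof}

We shall measure a bounded function $F$ on $(\R^n)^S$ by its $L^2$ averages around the
diagonal points $\bx=(x,\dots,x)$. Let $L>n$ be a multiple of $4$. Put
$$
\omega(y)=\prod_\nu(1+|y^\nu|)^{-L}\quad\text{on }\R^n,\qquad
W(z)=\prod_{i\in S}\omega(z_i)\quad\text{on }(\R^n)^S,
$$
and for $j\in\Z^d$ and $x\in\R^n$ define
$$
\cN_jF(x)=\Big(\int_{(\R^n)^S}|F(\bx+2^{-j}z)|^2W(z)\,dz\Big)^{1/2}.
$$
We write $\cN^L_j$ and $W^L$ when the value of $L$ matters; both decrease as $L$ grows.
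The values of $\cN_jF$ on a rectangle of $\cR_j$ are comparable. For functions of disjoint
sets of variables, $\cN_j(F\otimes G)=\cN_jF\cdot\cN_jG$.

\begin{lm}\label{avg}
The following estimates hold uniformly in $j,k\in\Z^d$ and $\la,\mu\in\N_0^d$.
\begin{enumerate}[\rm(a)]
\item If the derivatives of $\rho(2^j\cdot)$ of order at most $mdL$ are bounded by $1$,
then $\cN_j(\rho(D)F)\lesssim\cN_jF$ for $F\in L^2$.
\item If $\tau\in\{1,2\}^d$, $q>0$ and $\max\{q,2\}<t<\infty$, then
$$
\|(\cN_{k-\la}F_k)_k\|_{L^q(X_\tau)}\lesssim2^{\br\mu(\frac{|S|}2-\frac1t)}
\|(\cN_{k-\la-\mu}F_k)_k\|_{L^q(X_\tau)} .
$$
\item Let $|S|=1$ and $0<t\le2$. Suppose either that $v=u$ is band-limited at scale $k$,
or that $t\ge1$ and $v=\phi_k*u$ for a fixed Schwartz function $\phi$. Then
$$
\cN_{k-\la}v(x)\lesssim2^{\br\la(\frac1t-\frac12)}\sum_{l\ge0}2^{l(\frac nt-\frac L2)}
M_t(u\one_{B_l})(x),
$$
where $B_l=\{y:|y^\nu-x^\nu|\le2^{l+\la_\nu-k_\nu}\text{ for all }\nu\}$.
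\end{enumerate}
\end{lm}

\begin{proof}
(a) We may take $j=0$ and $x=0$. The weight $W^{-1/2}$ is comparable to the polynomial
$P(z)=\prod_{i,\nu}(1+|z_i^\nu|^2)^{L/4}$, and $|\partial^\alpha P|\lesssim P$. By
Plancherel's theorem and Leibniz's rule, $\bar\rho(D)$ is bounded on $L^2(P^2)$. The claim
is the dual statement.

(b) Let $j=k-\la$ and $x_0\in R\in\cR_{j-\mu}$. We have
$$
\cN_jF(x)^2=\int|F(z)|^2\prod_{i\in S}\omega_j(z_i-x)\,dz .
$$
Moreover $\omega_j\le2^{\br\mu}\omega_{j-\mu}$ and, since $L>n$,
$$
\frac1{|R|}\int_R\omega_j(z_i-x)\,dx\lesssim\omega_{j-\mu}(z_i-x_0).
$$
Using the first bound for all $i$, we find that
$\sup_R(\cN_jF)^2\lesssim2^{\br\mu|S|}\cN_{j-\mu}F(x_0)^2$. Using the second bound for one
$i$ and the first for the others, we find that the mean of $(\cN_jF)^2$ over $R$ is
$\lesssim2^{\br\mu(|S|-1)}\cN_{j-\mu}F(x_0)^2$. Therefore the functions
$u_k=\cN_{k-\la}F_k$ and $v_k=2^{\br\mu(|S|/2-1/t)}\cN_{k-\la-\mu}F_k$ satisfy
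$$
\Big(\frac1{|R|}\int_Ru_k^t\Big)^{1/t}\lesssim\inf_Rv_k,\qquad R\in\cR_{k-\la-\mu}.
$$
Fix $0<\delta<\min\{q,1\}$ and put $r=(t/\delta)'$. H\"older's inequality on each $R$
gives, for any $g_k\ge0$,
$$
\sum_k\int u_k^\delta g_k\lesssim\sum_k\int v_k^\delta\,M_rg_k .
$$
The dual exponents of $q/\delta$, $1/\delta$ and $2/\delta$ are finite and larger than
$r$. By the Fefferman--Stein inequality, $M_r$ is bounded on the dual of
$L^{q/\delta}(\ell^{1/\delta}(\ell^{2/\delta}))$. The claim follows by duality.

(c) We may take $k=0$. The function $\varpi(y)=\omega(2^{-\la}(y-x))^{1/2}$ satisfies
$\varpi(y)\le\varpi(y')(1+|y-y'|)^{dL/2}$. In the first case \eqref{PP} gives
$\|\varpi u\|_{L^\infty}\lesssim\|\varpi u\|_{L^t}$, and hence
$\|\varpi v\|_{L^2}\lesssim\|\varpi u\|_{L^t}$. In the second case this last bound follows
from Young's inequality. It remains to note that
$\cN_{-\la}v(x)=2^{-\br\la/2}\|\varpi v\|_{L^2}$, that $\varpi\lesssim2^{-lL/2}$ outside
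$B_{l-1}$, and that $|B_l|\approx2^{ln+\br\la}$.
\end{proof}

\section{The main lemma}

In this section and the next, $f_1,\dots,f_m$ are Schwartz functions with
$\|f_i\|_{H^{p_i}}\le1$. We write
$$
f_S=\bigotimes_{i\in S}f_i,\qquad
\beta_S=\sum_{i\in S}\Big(\frac1{p_i}-\frac12\Big)_+ .
$$
For $\tau\in\{0,1,2\}^d$, let $U_\tau(S)$ be the open set of those $\xi_S\in(\R^n)^S$
such that, for every $\nu$, at least $\tau_\nu$ of the vectors $\xi_i^\nu$, $i\in S$, are
nonzero.

Suppose that $p_S<\infty$. We call a bounded function $\si$ on $(\R^n)^S$
\emph{admissible} if for every $\tau\in\{0,1,2\}^d$, every
$\Phi\in C_c^\infty(U_\tau(S))$ and every $\ep>0$ there are $L$ and $C$, independent of
the $f_i$, such that
\begin{equation}\label{adm}
\Big\|\Big(\cN^L_{k-\la}\big[\Phi(2^{-k}D)\si(D)f_S\big]\Big)_{k\in\Z^d}
\Big\|_{L^{p_S}(X_\tau)}\le C\,2^{(\beta_S+\ep)\br\la},\qquad\la\in\N_0^d .
\end{equation}
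The parameter $\la$ is needed only to count derivatives.

\begin{lm}\label{ML}
If \eqref{adm} holds whenever $\tau\in\{1,2\}^d$, then $\si$ is admissible.
\end{lm}

\begin{proof}
Let $F=\si(D)f_S$, so that $\wh F\in L^1\cap L^2$. Fix $\tau$ and put
$A=\{\nu:\tau_\nu=0\}$. By Lemma~\ref{avg}(a) we may replace $\Phi$ by any function in
$C_c^\infty(U_\tau(S))$ that equals $1$ on its support. After a fixed shift of $k$ and
$\la$ we may therefore assume that $\Phi(\xi_S)=\prod_\nu\Phi^\nu(\xi_S^\nu)$, with
$\Phi^\nu=\theta$ for $\nu\in A$.

We first reduce to the case $\la_A=0$. For $\nu\in A$ write
$$
\theta(2^{-k_\nu}\eta)=\theta(2^{\la_\nu-k_\nu}\eta)
+\sum_{0\le l<\la_\nu}\psi(2^{l-k_\nu}\eta).
$$
This produces at most $\prod_\nu(1+\la_\nu)\lesssim2^{\ep\br\la}$ terms. After a shift of
$k$, each term is controlled by an expression of the form \eqref{adm} with some
$\tau'\ge\tau$, some $\la'\le\la$, and one of finitely many functions $\Phi'$. Moreover
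$\la'_\nu=0$ whenever $\tau'_\nu=0$. So from now on we assume that $\la_A=0$.

Let $\nu\in A$. If $\eta=(\eta_i)_{i\in S}\ne0$, then $\sum_i\eta_i\ne0$ or at least two
of the $\eta_i$ are nonzero. A partition of unity gives $\psi=\psi_1+\psi_2$, where
$\psi_1$ and $\psi_2$ are smooth and compactly supported in the first and the second of
these open sets, respectively. Put $\psi_3=\psi$. For $\eta\ne0$ we have
\begin{multline}\label{split}
e(2^{-k_\nu}z^\nu\cdot\eta)\,\theta(2^{-k_\nu}\eta)
=\sum_{j\le k_\nu}\psi_1(2^{-j}\eta)+\sum_{j\le k_\nu}\psi_2(2^{-j}\eta)\\
+\sum_{l\ge0}\big(e(2^{-k_\nu}z^\nu\cdot\eta)-1\big)\psi_3(2^{l-k_\nu}\eta).
\end{multline}
We multiply these identities over $\nu\in A$. The resulting terms correspond to the
partitions $A=A_1\cup A_2\cup A_3$, and we fix one of them. Let
$$
\Xi(\xi_S)=\prod_{\nu\notin A}\Phi^\nu(\xi_S^\nu)\prod_{r=1}^3\prod_{\nu\in A_r}
\psi_r(\xi_S^\nu),\qquad G_j=\Xi(2^{-j}D)F .
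$$
Then $\Xi\in C_c^\infty(U_{\tilde\tau}(S))$, where $\tilde\tau$ equals $\tau$ outside $A$,
$1$ on $A_1\cup A_3$, and $2$ on $A_2$. Since $\tilde\tau\in\{1,2\}^d$, the hypothesis
provides an $L'$ such that
\begin{equation}\label{hyp}
\|(\cN^{L'}_{j-\la}G_j)_j\|_{L^{p_S}(X_{\tilde\tau})}\lesssim2^{(\beta_S+\ep)\br\la}.
\end{equation}

Let $\cH=L^2((\R^n)^S,W^L(z)\,dz)$, with $L$ to be chosen. The $k$th entry in \eqref{adm}
is the norm in $\cH$ of the function
$z\mapsto[\Phi(2^{-k}D)F](\bx+2^{\la-k}z)$. Let $\mathsf T^\nu(y)$ be the operator that
adds $y\in(\R^{n_\nu})^S$ to the $\nu$th group of variables. For $j\in\Z^d$ and
$l\in\N_0^{A_3}$ define $u_{j,l}:\R^n\to\cH$ by
$$
u_{j,l}(x)(z)=\Big[\prod_{\nu\in A_3}\big(\mathsf T^\nu(2^{-j_\nu-l_\nu}z^\nu)-I\big)
\prod_{\nu\notin A}\mathsf T^\nu(2^{\la_\nu-j_\nu}z^\nu)\,G_j\Big](\bx).
$$
By \eqref{split}, the term that we have fixed is $\sum_lv_{k,l}$, where $v_{k,l}$ is the
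sum of $u_{j,l}$ over all $j$ such that
$$
j_\nu\le k_\nu\ \text{ on }A_1\cup A_2,\qquad j_\nu=k_\nu-l_\nu\ \text{ on }A_3,\qquad
j_\nu=k_\nu\ \text{ outside }A .
$$
These sums converge absolutely and uniformly, since $\sum_j\|\wh G_j\|_{L^1}<\infty$.

We claim that, if $L$ is large enough in terms of $L'$,
\begin{equation}\label{ujl}
\|u_{j,l}(x)\|_{\cH}\lesssim2^{-|l|}\,\cN^{L'}_{j-\la}G_j(x),
\qquad |l|=\sum_{\nu\in A_3}l_\nu .
\end{equation}
By scaling we may take $j=0$. Write $z=(z',z'')$, where $z'$ collects the groups
$\nu\in A$, and factor $W$ accordingly. The function $G_0$ is reproduced by convolution in
the variables $z'$ with a fixed Schwartz function. We let the differences fall on that
function. By the mean value theorem the new kernel, at the point $y'$, is bounded by
$C2^{-|l|}(1+|z'|)^{N}W^{L'}(y')$, where $N$ depends only on $L'$, $m$ and $d$. The
Cauchy--Schwarz inequality gives
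$$
|u_{0,l}(x)(z)|^2\lesssim2^{-2|l|}(1+|z'|)^{2N}
\int|G_0(\bx+2^\la(y',z''))|^2\,W^{L'}(y')\,dy' ,
$$
where we used $\la_A=0$. Integrating against $W^L(z)$ with $L\ge L'+2N$, we obtain
\eqref{ujl}.

Now fix $l$. Let $a$ collect the indices $j_\nu$ with $\tilde\tau_\nu=2$, and let $b$
collect those with $\tilde\tau_\nu=1$ and $\nu\notin A_1$. In the norm of $(v_{k,l})_k$ we
move the sum over $j_{A_2}$ to the outside by the triangle inequality, and we bound the
supremum over $k_{A_3}$ by an $\ell^2$ sum. This gives
$$
\big\|(\|v_{k,l}\|_{\cH})_k\big\|_{X_\tau}\le
\sum_a\Big(\sum_b\sup_{k_{A_1}}\Big\|\sum_{j_{A_1}\le k_{A_1}}u_{j,l}\Big\|_{\cH}^2
\Big)^{1/2}.
$$
The frequencies of $u_{j,l}$ are the sums $\xi=\sum_{i\in S}\xi_i$, with $\xi_S$ in the
spectrum of $G_j$. By the choice of $\psi_1$ they satisfy $|\xi^\nu|\approx2^{j_\nu}$ for
$\nu\in A_1$. Hence Lemma~\ref{max} applies with $B=A_1$. Together with \eqref{ujl} and
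\eqref{hyp}, it yields
$$
\big\|(\|v_{k,l}\|_{\cH})_k\big\|_{L^{p_S}(X_\tau)}\lesssim
\big\|(\|u_{j,l}\|_{\cH})_j\big\|_{L^{p_S}(X_{\tilde\tau})}\lesssim
2^{-|l|}\,2^{(\beta_S+\ep)\br\la}.
$$
We raise this to the power $\min\{1,p_S\}$ and sum in $l$ to complete the proof.
\end{proof}

\section{The proof of Theorem \ref{main}}

\begin{proof}
We build the symbol \eqref{flag} by four operations and check that each of them produces
an admissible symbol. By Lemma~\ref{ML}, we only have to verify \eqref{adm} for
$\tau\in\{1,2\}^d$. The constants obtained at each step depend on the symbols only through
the constants in the hypotheses of that step.

\vspace{4pt}
\noindent{\em (i) One function.}
If $p_i<\infty$, the symbol $1$ is admissible on $S=\{i\}$.

The set $U_\tau(S)$ is empty unless $\tau=(1,\dots,1)$, and then $X_\tau=\ell^2$. Let
$u_k=\Phi(2^{-k}D)f_i$. By \eqref{PP2} and \eqref{FS},
$\|(u_k)\|_{L^{p_i}(\ell^2)}\lesssim\|f_i\|_{H^{p_i}}$. Choose $t<\min\{p_i,2\}$ with
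$1/t-1/2=\beta_S+\ep$. If $L>2n/t$, Lemma~\ref{avg}(c) gives
$\cN_{k-\la}u_k\lesssim2^{(\beta_S+\ep)\br\la}M_tu_k$, and we conclude by \eqref{FS}.

\vspace{4pt}
\noindent{\em (ii) Tensor products.}
If $\si'$ and $\si''$ are admissible on disjoint sets $S'$ and $S''$, then
$\si'\otimes\si''$ is admissible on $S=S'\cup S''$.

The open sets $U_{\tau'}(S')\times U_{\tau''}(S'')$ with $\tau'+\tau''=\tau$ cover
$U_\tau(S)$. By a partition of unity and Lemma~\ref{avg}(a), we may assume that
$\Phi=\Phi'\otimes\Phi''$ with $\Phi'\in C_c^\infty(U_{\tau'}(S'))$ and
$\Phi''\in C_c^\infty(U_{\tau''}(S''))$. Each entry in \eqref{adm} is then the product of
the entries for $S'$ and $S''$. The claim follows from \eqref{hol} and H\"older's
inequality, because $1/p_S$ and $\beta_S$ are additive in $S$. Note that $\tau'$ and
$\tau''$ may have vanishing entries; this is why Lemma~\ref{ML} is needed.

\vspace{4pt}
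\noindent{\em (iii) Bounded functions.}
If $\si'$ is admissible on $S'$, $i\notin S'$ and $p_i=\infty$, then $\si'\otimes1$ is
admissible on $S=S'\cup\{i\}$.

Here $p_S=p_{S'}$ and $\beta_S=\beta_{S'}$. We make the same reduction as in (ii); now
$\tau''\in\{0,1\}^d$. Let $v_k=\Phi''(2^{-k}D)f_i$. On each $R\in\cR_{k-\la}$ let $a_k$ be
the supremum over $R$ of $\cN_{k-\la}[\Phi'(2^{-k}D)\si'(D)f_{S'}]$. It suffices to show
that
\begin{equation}\label{inf}
\|(a_k\,\cN_{k-\la}v_k)_k\|_{L^{p_S}(X_\tau)}\lesssim
2^{\ep\br\la}\|(a_k)_k\|_{L^{p_S}(X_{\tau'})}
\end{equation}
for $0<\ep<1/2$ and $L>4n$. Apply Lemma~\ref{level} to $(a_k)$, with the space $X_{\tau'}$
and the index shifted by $\la$. Thus $E_k^h$ is a union of rectangles of $\cR_{k-\la}$.

Let $B=\{\nu:\tau''_\nu=1\}$, and let $\ga$ be a $B$-kernel with $\wh\ga\ne0$ on the
support of $\Phi''$. Then $v_k=\phi_k*(\ga_k*f_i)$ for a Schwartz function $\phi$. If
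$x\in E_k^h$, the set $B_{l+1}$ of Lemma~\ref{avg}(c) is contained in
$$
O_l=\{M\one_{\Omega_h}>c2^{-ln}\},\qquad |O_l|\lesssim2^{2ln}|\Omega_h| ,
$$
for a small constant $c$. Hence $\ga_k*f_i=\ga_k*(f_i\one_{O_l})$ on $B_l$. With
$1/t=1/2+\ep$, Lemma~\ref{avg}(c) gives
$$
\one_{E_k^h}\,\cN_{k-\la}v_k\lesssim2^{\ep\br\la}\sum_{l\ge0}2^{l(n-L/2)}
M_t\big(\ga_k*(f_i\one_{O_l})\big).
$$
For $2\le q<\infty$ we have
$\|(\ga_k*g)_k\|_{L^q(X_{\tau''})}\lesssim\|g\|_{L^q}$, by the Fefferman--Stein inequality
in the parameters outside $B$ and the Littlewood--Paley inequality in the parameters in
$B$. Since $t<2$, \eqref{FS} now shows that
$$
\|(\one_{E_k^h}\,\cN_{k-\la}v_k)_k\|_{L^q(X_{\tau''})}\lesssim
2^{\ep\br\la}|\Omega_h|^{1/q}.
$$
Put $g_h=2^{-\ep\br\la}\|(a_k\one_{E_k^h}\,\cN_{k-\la}v_k)_k\|_{X_\tau}$. The last bound,
Lemma~\ref{level}, \eqref{hol} and the Cauchy--Schwarz inequality give
\begin{equation}\label{gh}
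\int(2^{-h}g_h)^q\lesssim|\Omega_h|
\end{equation}
for $1\le q<\infty$. The same holds for $0<q<1$, because $g_h$ vanishes outside a set of
measure $O(|\Omega_h|)$. For $0<q_0<p_S<q_1<\infty$ we have the numerical inequality
$$
\Big(\sum_hg_h\Big)^{p_S}\lesssim
\sum_h2^{hp_S}\big((2^{-h}g_h)^{q_0}+(2^{-h}g_h)^{q_1}\big).
$$
Indeed, if the right side equals $2^{Np_S}$, then $g_h\le2^{h+(N-h)p_S/q}$ for both
$q=q_0$ and $q=q_1$; we use $q_1$ for $h\le N$ and $q_0$ for $h>N$. We integrate this
inequality and use \eqref{gh}. Since
$\sum_h2^{hp_S}|\Omega_h|\approx\|(a_k)\|_{L^{p_S}(X_{\tau'})}^{p_S}$, we obtain
\eqref{inf}.

\vspace{4pt}
\noindent{\em (iv) Multiplication by a H\"ormander symbol.}
If $\si$ is admissible on $S$ and $\|\rho\|_s\le1$, where $s_\nu>n_\nu\kappa_S$ for all
$\nu$, then $\rho\si$ is admissible on $S$.

Since $\kappa_S=\beta_S+|S|/2-\min\{1/2,1/p_S\}$, we can choose $t>\max\{p_S,2\}$ such
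that, for all small $\ep>0$,
\begin{equation}\label{gap}
s_\nu>n_\nu\Big(\beta_S+\ep+\frac{|S|}2-\frac1t\Big),\qquad \nu=1,\dots,d .
\end{equation}
Let $F_k=\Phi(2^{-k}D)\si(D)f_S$. As $\tau\in\{1,2\}^d$, a finite sum of dyadic dilates of
$\Psi$ equals $1$ on the support of $\Phi$. On this support, by the definition of
$\|\rho\|_s$ and Bernstein's inequality,
$$
\rho(2^k\cdot)=\sum_{\mu\in\N_0^d}\rho_{k,\mu},\qquad\text{where}\quad
\|\partial^\alpha[\rho_{k,\mu}(2^{-\mu}\cdot)]\|_{L^\infty}\le C_\alpha2^{-\mu\cdot s}.
$$
We apply Lemma~\ref{avg}(b), then Lemma~\ref{avg}(a) with $j=k-\la-\mu$, and then the
admissibility of $\si$:
\begin{align*}
\big\|\big(\cN_{k-\la}&[\rho_{k,\mu}(2^{-k}D)F_k]\big)_k\big\|_{L^{p_S}(X_\tau)}\\
&\lesssim2^{\br\mu(\frac{|S|}2-\frac1t)}\,2^{-\mu\cdot s}\,
\|(\cN_{k-\la-\mu}F_k)_k\|_{L^{p_S}(X_\tau)}\\
&\lesssim2^{\br\mu(\beta_S+\ep+\frac{|S|}2-\frac1t)-\mu\cdot s}\,
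2^{(\beta_S+\ep)\br\la}.
\end{align*}
By \eqref{gap} the right side decays geometrically in every $\mu_\nu$. Summing in $\mu$
gives \eqref{adm} for $\rho\si$.

\vspace{4pt}
\noindent{\em (v) Conclusion.}
Normalize $\|\si_S\|_{s_S}\le1$. We show by induction on $|S|$ that for each
$S\in\cS\cup\{\{1,\dots,m\}\}$, the product of the $\si_{S'}$ with $S'\in\cS$ and
$S'\subset S$ is admissible on $S$. Since $\cS$ is laminar, $S$ is the disjoint union of
the maximal members of $\cS$ properly contained in $S$ and of some singletons. Each of
these blocks is covered by the induction hypothesis or by (i), except for the singletons
with $p_i=\infty$. Not all blocks are of this last kind, because $p_S<\infty$. We combine
the blocks by (ii) and (iii). If $S\in\cS$, we then multiply by $\si_S$ using (iv).

Thus $\si$ is admissible on $S=\{1,\dots,m\}$. Take $\tau=0$, $\la=0$ and $\Phi(0)=1$ in
\eqref{adm}, and let $F_k=\Phi(2^{-k}D)\si(D)f_S$. By \eqref{PP},
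$|F_k(\bx)|\lesssim\cN_kF_k(x)$, and therefore
$$
\Big\|\sup_{k\in\Z^d}|T_{\si\Phi(2^{-k}\cdot)}(f_1,\dots,f_m)|\Big\|_{L^p}\lesssim1 .
$$
Letting all $k_\nu$ tend to infinity, we obtain \eqref{est}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{one}]
We may assume that all $s_S$ equal one number $s$. For each nonempty $S$ choose a
partition of unity $1=\sum_{i\in S}\chi_{S,i}(\xi_S)$, smooth away from the origin and
homogeneous of degree zero, with $|\xi_i|\approx|\xi_S|$ on the support of $\chi_{S,i}$.
Multiply $\si$ by the partition for $S_1=\{1,\dots,m\}$. In the term with index $i_1$,
insert the partition for $S_2=S_1\setminus\{i_1\}$, and continue as long as $S_j$ contains
a member of $\cS$. This writes $\si$ as a finite sum of products
$\prod_j\rho_j(\xi_{S_j})$, where
$$
\rho_j=\chi_{S_j,i_j}\prod_{S\in\cS,\ i_j\in S\subset S_j}\si_S .
$$
For the sets $S$ in this product, $|\xi_S|\approx|\xi_{S_j}|$ on the support of $\rho_j$.
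Since $\Lambda^s$ is an algebra, $\|\rho_j\|_s$ is controlled by the product of their
norms $\|\si_S\|_s$. The sets $S_j$ are nested, $p_{S_j}<\infty$, and
$\kappa_{S_j}\le\kappa_{S_1}$. So Theorem~\ref{main} applies to each term.
\end{proof}

\section{Necessary Conditions}

Our examples are periodic. We call a trigonometric polynomial on $\T^n$ \emph{proper} if
each of its frequencies has $\xi^\nu\ne0$ for all $\nu$. For such polynomials $T_\si$ and
the $H^q$ quasi-norms are defined as before, and the Littlewood--Paley inequality gives
$\|P\|_{H^q(\T^n)}\lesssim\|P\|_{L^\infty}$ for every $q$. We use the usual transference
argument of de Leeuw. In this lemma $p=\infty$ is allowed.

\begin{lm}\label{tr}
Let $\si$ be bounded, and continuous wherever all $\xi_i^\nu$ are nonzero. Suppose that
$\|T_\si(f_1,\dots,f_m)\|_{L^p}\le A\prod_i\|f_i\|_{H^{p_i}}$ for Schwartz functions. Then
the same estimate holds on $\T^n$ for proper polynomials, with a constant $CA$.
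\end{lm}

\begin{proof}
Let $\wh\varphi\in C_c^\infty$ and $\varphi(0)=1$, and put
$f_i(x)=P_i(x)\varphi(\delta x)$. As $\delta\to0$, only a fixed finite set of $k$
contributes to the square function of $f_i$, and
$$
\Psi(2^{-k}D)f_i(x)=\varphi(\delta x)\Psi(2^{-k}D)P_i(x)
+O\big(\delta(1+|\delta x|)^{-N}\big)
$$
for every $N$. Hence
$\limsup\delta^{n/p_i}\|f_i\|_{H^{p_i}}\lesssim\|P_i\|_{H^{p_i}(\T^n)}$. By the continuity
of $\si$, the difference
$T_\si(f_1,\dots,f_m)-\varphi(\delta\,\cdot)^mT_\si(P_1,\dots,P_m)$ tends to zero
uniformly. We take $L^p$ norms over the ball $|x|\le1/\delta$ and let $\delta\to0$.
\end{proof}

In the next example two of the inputs are used to produce variable coefficients. With
their help the operator multiplies the dyadic pieces of the third input by oscillating
factors, which move all these pieces to the same frequency.

\begin{proof}[Proof of Theorem~\ref{cross}]
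After relabeling, there are $S,S'\in\cS$ with $1\in S\setminus S'$, $2\in S\cap S'$ and
$3\in S'\setminus S$. We take all other factors in \eqref{flag} equal to $1$. Let $u$ and
$v$ be the first coordinates of $x^1$ and $x^2$. The polynomials below depend only on
$(u,v)$. If $d\ge3$, we make them proper by multiplying them by
$\prod_{\nu\ge3}e(x_1^\nu)$, which does not affect the argument.

Fix a large integer $J$. Put $N_a=10^am$ and consider the Riesz products
$$
R_a(t)=\prod_{b=1}^a\Big(1+\frac{\sqrt{-1}}{\sqrt J}\cos2\pi N_bt\Big),
\qquad 0\le a\le J .
$$
They satisfy $|R_a|\le2$ and have mean $1$. The spectrum of $R_{a-1}$ lies in
$[-N_a/9,N_a/9]$, and
$$
R_J(t)-1=\frac{\sqrt{-1}}{2\sqrt J}\sum_{a=1}^J\big(e(N_at)+e(-N_at)\big)R_{a-1}(t).
$$

Next let $K\ge2N_J$ be an integer and put $M_l=10^lmK$. The normalized Fej\'er kernel
$\Gamma(t)=(\sin\pi Kt)^2/(K\sin\pi t)^2$ has its spectrum in $(-K,K)$, and
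$\sum_{l=1}^K\Gamma(t-l/K)=1$. With $c_{a,l}=e(-N_al/K)$, define
$$
F(t)=\sum_{l=1}^K\Gamma\Big(t-\frac lK\Big)e(M_lt),\qquad
F_a(t)=\sum_{l=1}^Kc_{a,l}\,\Gamma\Big(t-\frac lK\Big)e(M_lt).
$$
Then $|F|\le1$. On the set $E_K=\{t:\operatorname{dist}(Kt,\Z)\le1/10\}$ one of the terms
of $F$ has modulus at least $3/4$, so that $|F|\ge1/2$ there. Moreover,
\begin{equation}\label{Fa}
|F_a(t)-e(-N_at)F(t)|\lesssim N_a\sum_{l=1}^K\Gamma\Big(t-\frac lK\Big)
\operatorname{dist}\Big(t-\frac lK,\Z\Big)\lesssim\frac{N_J\log K}K .
\end{equation}
Our inputs are
$$
P_1=e(u)F(v),\qquad P_2=R_J(u+v)-1,\qquad P_3=F(u)e(v),
$$
and $P_i=e(u+v)$ for $i\ge4$. They are all bounded by $3$.

On $(\R^{n_\nu})^S$ and on $(\R^{n_\nu})^{S'}$ let
$\zeta_i(\eta)=\theta(4(\eta-\mathbf e_i))$, where $\mathbf e_i$ is the unit vector along
the first coordinate of $\eta_i$. Define
\begin{align*}
\si_S(\xi_S)&=\sum_{a=1}^J\sum_{l=1}^Kc_{a,l}\,
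\zeta_2(\xi_S^1/N_a)\,\zeta_1(\xi_S^2/M_l),\\
\si_{S'}(\xi_{S'})&=\sum_{a=1}^J\sum_{l=1}^Kc_{a,l}\,
\zeta_3(\xi_{S'}^1/M_l)\,\zeta_2(\xi_{S'}^2/N_a).
\end{align*}
These are sums of lacunary dilates of fixed smooth functions supported in products of
annuli. For each $s$, their H\"ormander norms are therefore bounded independently of $J$
and $K$.

At the frequencies of the inputs, each bump function is either $0$ or $1$. The factor
$\zeta_1(\xi_S^2/M_l)$ selects the $l$th term of $P_1$, and $\zeta_3(\xi_{S'}^1/M_l)$
selects the $l$th term of $P_3$. Because $3\notin S$ and $1\notin S'$, each of the factors
$\zeta_2(\xi_S^1/N_a)$ and $\zeta_2(\xi_{S'}^2/N_a)$ selects the term of $P_2$ that
contains $e(N_at)R_{a-1}(t)$. Consequently
$$
|T_\si(P_1,\dots,P_m)|=\frac1{2\sqrt J}
\Big|\sum_{a=1}^JF_a(u)F_a(v)\,e(N_a(u+v))\,R_{a-1}(u+v)\Big| .
$$
Let $K\to\infty$ with $J$ fixed. By \eqref{Fa} the right side equals
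$$
\frac1{2\sqrt J}\,|F(u)F(v)|\,|Q(u+v)|+o(1),\qquad Q=\sum_{a=1}^JR_{a-1},
$$
uniformly in $(u,v)$. The polynomial $Q$ has mean $J$ and $|Q|\le2J$. So $|Q|\ge J/2$ on a
set of measure at least $1/3$. Since $\one_{E_K}(u)\one_{E_K}(v)$ tends weakly to $1/25$,
we conclude that
$$
\liminf_{K\to\infty}\|T_\si(P_1,\dots,P_m)\|_{L^p(\T^n)}\gtrsim\sqrt J .
$$
As $J$ is arbitrary, Lemma~\ref{tr} shows that \eqref{est} cannot hold.
\end{proof}

The lower bound for the smoothness comes from a periodic version of the examples in
\cite[Section 5]{GHH}; see also \cite{KMT}.

\begin{proof}[Proof of Theorem~\ref{nec}]
Fix $S\in\cS$ and take all other factors equal to $1$. For $i\notin S$ let
$f_i(x)=g_i(x)e(R\sum_\nu x_1^\nu)$, where $\wh g_i\in C_c^\infty$. For large $R$ we have
$\|f_i\|_{H^{p_i}}\lesssim\|g_i\|_{L^{p_i}}$. By the converse of H\"older's inequality,
$T_{\si_S}$ maps $\prod_{i\in S}H^{p_i}$ to $L^{p_S}$ with norm $O(\|\si_S\|_{s_S})$. We
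transfer this estimate to $\T^n$ by Lemma~\ref{tr}. Fix $\nu$. Using symbols that depend
only on $\xi_S^\nu$, and polynomials that are fixed characters in the other groups of
variables, we are reduced to the case $d=1$, $n=n_\nu$, $s=s_{S,\nu}$.

Suppose that $p_S=\infty$, and fix $i_0\in S$. The polynomials
$P_{i_0}=\sum_{a=1}^Na^{-1}\sin2\pi ax_1$ are uniformly bounded. Let $P_i=e(x_1)$ for the
other $i\in S$, and let $\si_S$ be the first coordinate of $\xi_{i_0}$ divided by
$|\xi_S|$. The output at $x=0$ has modulus $\sum_{a=1}^N(a^2+|S|-1)^{-1/2}$, which is
unbounded. Hence $p_S<\infty$.

Now let $0\ne\varphi\in C_c^\infty((1,2)^n)$ with $\varphi\ge0$, and put
$$
P_i(x)=\sum_{a\in\Z^n}\ep_i(a)\varphi(a/N)e(a\cdot x),\qquad i\in S .
$$
If $p_i<2$ we take $\ep_i=1$, and Poisson summation gives
$\|P_i\|_{H^{p_i}}\lesssim N^{n(1-1/p_i)}$. If $p_i\ge2$ we take for $\ep_i$ a tensor
product of Rudin--Shapiro signs, so that $\|P_i\|_{H^{p_i}}\lesssim N^{n/2}$. For any
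signs $\ep_0$, the symbol
$$
\si_S(\xi_S)=\sum_{a_S\in(\Z^n\cap[N,2N]^n)^S}\ep_0\Big(\sum_{i\in S}a_i\Big)
\prod_{i\in S}\ep_i(a_i)\ \theta(10(\xi_S-a_S))
$$
satisfies $\|\si_S\|_s\lesssim N^s$. The output is $\sum_b\ep_0(b)c_b\,e(b\cdot x)$, where
$c_b\ge0$, $c_b=0$ unless $|b|\lesssim N$, and $\sum_bc_b\approx N^{n|S|}$.

If $\ep_0=1$, the output is $\gtrsim N^{n|S|}$ on a ball of radius $c/N$, so its $L^{p_S}$
norm is $\gtrsim N^{n(|S|-1/p_S)}$. By Khinchine's inequality, for some choice of $\ep_0$
this norm is $\gtrsim\|c\|_{\ell^2}\gtrsim N^{n(|S|-1/2)}$. Dividing the larger of these
two bounds by $\prod_i\|P_i\|_{H^{p_i}}$, we get $N^{n\kappa_S}\lesssim N^s$. Therefore
$s\ge n\kappa_S$.
\end{proof}

\end{document}
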